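\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\def\ZZ{{\mathbf Z}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\AAA{{\mathbf A}}
\def\PP{{\mathbf P}}
\def\KK{{\mathbf K}}
\def\Gm{{\mathbf G}_m}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cW{\mathcal{W}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\fra{\mathfrak{a}}
\def\frm{\mathfrak{m}}
\def\frn{\mathfrak{n}}
\def\frA{\mathfrak{A}}
\def\frB{\mathfrak{B}}
\def\nvol{\widehat{\operatorname{vol}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\codim}{codim}

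\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\title[Minimal log discrepancies and local volume]{Minimal log discrepancies on singularities with local volume bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,x)$ range over the klt singularities of a given dimension whose normalized volume is at least a given positive number. We prove that the minimal log discrepancies and the $a$-log canonical thresholds of pairs on these germs satisfy the Ascending Chain Condition, provided that the coefficients lie in a set satisfying the Descending Chain Condition. For finite sets of coefficients, the minimal log discrepancy is computed by a divisor of uniformly bounded discrepancy. The hypothesis concerns only the ambient germ, and it holds for every collection of klt varieties with formally bounded singularities.
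\end{abstract}

\maketitle

\section{Introduction}

Singularities of pairs are measured by two closely related numbers, the log canonical threshold and the minimal log discrepancy. Shokurov conjectured that in fixed dimension each of them satisfies the ascending chain condition (ACC) when the coefficients vary in a set satisfying the descending chain condition (DCC). For log canonical thresholds, de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM} proved this on klt varieties with formally bounded singularities, and Hacon, M\textsuperscript{c}Kernan and Xu \cite{HMX} proved it in general.

The conjecture for minimal log discrepancies is open. Together with lower semicontinuity, it implies the termination of flips \cite{Sho}. Proofs of lower semicontinuity have recently been announced by Landi \cite{Lan} and by J.~Liu (see \cite{GNS}); we make no use of these results. The purpose of this paper is to extend the theorem of \cite{dFEM} to minimal log discrepancies and to $a$-log canonical thresholds, on a larger class of ambient varieties.

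We work over an algebraically closed field $k$ of characteristic zero. Let $x$ be a closed point of a klt variety $X$, and let $\Gamma\subset\RR_{>0}$. A \emph{$\Gamma$-ideal} is a formal product $\frA=\prod_j\fra_j^{c_j}$ of nonzero ideals, with $c_j\in\Gamma$. For a divisor $E$ over $X$ we denote by $A_X(E)$ its log discrepancy, and we put $a_E(X,\frA)=A_X(E)-\ord_E(\frA)$. If $(X,\frA)$ is log canonical at $x$, then $\mld_x(X,\frA)$ is the minimum of $a_E(X,\frA)$ over the divisors with center $x$. Otherwise it is $-\infty$. If $a\geq 0$, $\mld_x(X,\frB)\geq a$, and $x$ lies in the support of $\frA$, we put
$$a\text{-}\lct_{(X,\frB),x}(\frA)=\max\{c\geq 0\mid \mld_x(X,\frB\cdot\frA^c)\geq a\}.$$
For $a=0$ this is the mixed log canonical threshold of \cite{dFEM}. Finally, $\nvol(x,X)$ denotes the normalized volume of the germ \cite{Li}.

The following is our main result.

\begin{theorem}\label{main}
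Fix a positive integer $n$, real numbers $v>0$ and $a\geq 0$, and a DCC set $\Gamma\subset\RR_{>0}$. Let $(X,x)$ vary over the $n$-dimensional klt germs with $\nvol(x,X)\geq v$, and let $\frA$ and $\frB$ vary over the $\Gamma$-ideals on $X$. Then
\begin{enumerate}
\item[i)] the set of all thresholds $a\text{-}\lct_{(X,\frB),x}(\frA)$ satisfies ACC;
\item[ii)] the set of all $\mld_x(X,\frA)$ satisfies ACC;
\item[iii)] the set of all $\mld_x(X,B)$, where $B$ is an $\RR$-Cartier divisor with coefficients in $\Gamma$, satisfies ACC.
\end{enumerate}
\end{theorem}

We deduce it from a uniform version of the boundedness conjecture of Musta\c{t}\u{a} and Nakamura \cite{MN}, who stated it for a fixed germ.

\begin{theorem}\label{bounded}
Given $n$, $v>0$, and a finite set $I\subset\RR_{>0}$, there is $\ell$ with the following property. If $(X,x)$ is an $n$-dimensional klt germ with $\nvol(x,X)\geq v$, and $\frA$ is an $I$-ideal such that $(X,\frA)$ is log canonical, then $\mld_x(X,\frA)$ is computed by a divisor $E$ with $A_X(E)\leq\ell$.
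\end{theorem}

The normalized volume depends only on the completed local ring and is constructible in families \cite{Xu}. Hence both theorems apply to klt varieties with formally bounded singularities, and the main theorem of \cite{dFEM} is contained in the case $a=0$ of Theorem~\ref{main}~i). Our hypothesis is strictly weaker than formal boundedness. For example, the threefolds $x_1x_2+x_3^2+x_4^m=0$, with $m\geq 3$, have unbounded Tjurina numbers. They all degenerate to $x_1x_2+x_3^2=0$, so their volumes are bounded below by \cite{BL}.

Let us compare these statements with earlier work. ACC for minimal log discrepancies is known for surfaces \cite{Ale}, toric pairs \cite{Amb2}, and exceptional singularities \cite{HLS}. Nakamura \cite{Nak} proved that log discrepancies are discrete when the Gorenstein index is fixed and $\Gamma$ is finite. On a fixed germ, Kawakita showed that assertions i), ii) and the boundedness conjecture are equivalent \cite{Kaw1}, and he proved them in dimension three \cite{Kaw2}. Chen and Lin \cite{CL} treat bounded threefolds and, in any dimension, pairs whose boundary is also bounded. The result closest to ours in form is due to Han, Liu and Qi \cite{HLQ}, who prove ACC when the volume of the \emph{pair} is bounded below. That assumption keeps the pairs uniformly klt. The difficulty here comes from pairs that approach a non-klt one, and this happens already when $X$ is smooth.

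We do not prove the full conjecture, and our result does not imply the termination of flips. The volume bound provides finite projections to affine space with bounded degree and controlled discriminant (Lemma~\ref{projection}), and we do not know how to dispense with them.

Here is the idea of the proof. Suppose that $a_E(X,\frA)$ is bounded but $\ord_E(\frA)$ is very large. We show that the latter can be decreased without increasing the former. We regard $E$ as a family of arcs, and take a limit at the scale $\ord_E(\frA)$. As in \cite{dFM} the limit is taken along an ultrafilter, but here it is a variety over a valued field. A Minimal Model Program shows that the limit arc lies on a Fano variety with a log Calabi--Yau boundary. On this variety we move the arc toward the reduced part of the boundary, and then we return to $X$ by Hensel's lemma.

The arc is moved by means of Krull's principal ideal theorem, as in the proof of inversion of adjunction in \cite{EMY}. On a singular variety this requires two tools of a general nature, which we develop in the appendices. The first appendix contains dimension estimates in Drinfeld's model \cite{Dr} for the deformations of an arc. The second one constructs rational curves that avoid the singular locus. Its main result, Theorem~\ref{cone}, has the following consequence.

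\begin{theorem}\label{fano}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theorem}

For surfaces this is due to Keel and M\textsuperscript{c}Kernan \cite{KMc}. Our argument starts from the free curves of higher genus found by Jovinelly, Lehmann and Riedl \cite{JLR}.

\section{Log discrepancies and weights of arcs}

By a \emph{$t$-field} we mean a complete discretely valued extension $L$ of $k((t))$, with uniformizer $t$ and algebraically closed residue field. We write $\ord$ for its valuation and $\cO_L$ for its valuation ring. Every extension $K\subseteq L$ of $t$-fields is isomorphic to some $\kappa((t))\subseteq\kappa'((t))$. Let $\Der(L/K)$ be the module of $\cO_K$-linear derivations of $\cO_L$. Note that $\ord\partial u\geq\ord u$ for every such derivation $\partial$ and every $u\in L$. For $u=(u_1,\ldots,u_m)\in L^m$ we write $du=du_1\wedge\cdots\wedge du_m$, and
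$$\wt_K(du)=\min\{\ord\det(\partial_iu_j)\mid\partial_1,\ldots,\partial_m\in\Der(L/K)\}\in\ZZ\cup\{\infty\}.$$

An \emph{$\RR$-function} on a variety $Y$ is a formal product of real powers of nonzero rational functions. An \emph{$\RR$-form} is a product $\eta=\psi\,du$ of an $\RR$-function and a nonzero rational form of top degree. If $Y$ is defined over a subfield of $K$, and $\gamma\in Y(L)$ is a point where the factors of $\psi$ are invertible and $u$ is a system of coordinates, we define the \emph{weight}
$$\wt_\gamma(\eta)=\ord\psi(\gamma)+\wt_K(du(\gamma)).$$
A point of finite weight maps to the generic point of $Y$. A wedge product of logarithmic differentials has nonnegative weight at every point. This is a variant of the weight function of \cite{MNi} and of the K\"ahler seminorm of \cite{Tem}.

\begin{lemma}\label{fubini}
Weights do not change when $L$ is enlarged. Moreover, let $z\in L^m$ satisfy $\wt_K(dz)<\infty$, and let $K_1$ be the completion of the algebraic closure of $K(z)$ in $L$. For every $t$-field $L'\supseteq K_1$ the following hold.
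\begin{enumerate}
\item[i)] If $u$ is a tuple in $L'$, then $\wt_K(dz\wedge du)=\wt_K(dz)+\wt_{K_1}(du)$.
\item[ii)] If $u\in L'$ and $\wt_{K_1}(du)\geq\rho$, then $u\in K_1+t^\rho\cO_{L'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In an extension of $t$-fields derivations extend, and the larger valuation ring is the completion of a free module over the smaller one. Hence the module of all vectors $\partial u$ is compatible with extensions of $L$. This proves the first assertion.

For i), choose $\partial_1,\ldots,\partial_m\in\Der(K_1/K)$ such that the $\partial_iz$ form a basis of the module of all $\partial z$, and extend them to $L'$. Every element of $\Der(L'/K)$ is the sum of an $\cO_{L'}$-combination of the $\partial_i$ and of a derivation that kills $z$, and therefore kills $K_1$. Thus the determinants to be considered are block triangular. For ii), write the extension as $\kappa((t))\subseteq\kappa'((t))$. The coefficients of $u$ in degrees $<\rho$ are killed by all $\kappa$-derivations of $\kappa'$, so they lie in $\kappa$.
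\end{proof}

For a klt germ $(X,x)$ over $k$, we take $K=k((t))$. If $rK_X$ is Cartier, we denote by $\omega$ the $r$-th root of a generator of $\cO_X(rK_X)$, viewed as an $\RR$-form.

\begin{lemma}\label{arcs}
Let $\phi=\prod_jf_j^{c_j}$, with $f_j\in\cO_{X,x}$ and $c_j>0$, be such that $(X,\dv\phi)$ is log canonical. Fix a log resolution $\mu$ of this pair such that $\mu^{-1}(x)$ is a divisor.
\begin{enumerate}
\item[i)] For every divisor $E$ with center $x$ there is an arc $\gamma\in X(\cO_L)$ that induces the valuation $\ord_E$ and satisfies $\wt_\gamma(\omega/\phi)=a_E(X,\dv\phi)$.
\item[ii)] For every arc $\gamma\in X(\cO_L)$ through $x$ of finite weight, there is a component $E$ of $\mu^{-1}(x)$ such that $a_E(X,\dv\phi)\leq\wt_\gamma(\omega/\phi)$ and $\ord_E\phi\leq\ord\phi(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In suitable local coordinates on a log resolution, $\omega/\phi$ is a unit times
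$$y_1^{a_1}\cdots y_s^{a_s}\,\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_s}{y_s}\wedge dy_{s+1}\wedge\cdots\wedge dy_n,$$
where the $a_j\geq 0$ are the log discrepancies of the divisors $y_j=0$. The weight at $\gamma$ is therefore at least $\sum_ja_j\ord y_j(\gamma)$, and in ii) we may take any component of $\mu^{-1}(x)$ through the center of the lift of $\gamma$. For i), write the completed local ring of $E=(y_1=0)$ as $k(E)[[y_1]]$, and send $y_1$ to $ct$, where $c$ is an indeterminate.
\end{proof}

The next lemma records what we need from the lower bound on the volume.

\begin{lemma}\label{projection}
Given $n$ and $v>0$, there are positive integers $r$ and $N$ such that every $n$-dimensional klt germ with $\nvol(x,X)\geq v$ has the following properties.
\begin{enumerate}
\item[i)] If $D$ is a $\QQ$-Cartier Weil divisor, then $rD$ is Cartier.
\item[ii)] There is a system of parameters $x_1,\ldots,x_n$ such that $\widehat{\cO}_{X,x}$ is free of rank at most $N$ over $k[[x_1,\ldots,x_n]]$, and its discriminant $\Delta$ satisfies $\ord_E\Delta\leq N\cdot A_X(E)$ for every $E$ with center $x$.
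\item[iii)] Some divisor $E$ with center $x$ has $A_X(E)\leq Nn$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion i) is a consequence of the finite degree formula, see \cite{XZ1}. For ii) we use the stable degeneration theorem \cite{XZ2} and the boundedness of K-semistable Fano cones of volume at least $v$ \cite{XZ3}. Together they give a flat $\QQ$-Gorenstein family $\cX\to\AAA^1$ with a section, whose germs at the nonzero points are isomorphic to $(X,x)$, and whose germ $\cX_0$ at zero is klt and belongs to a bounded family depending only on $n$ and $v$.

A general linear projection $\cX_0\to\AAA^n$ has bounded degree, and its discriminant divides a nonzero polynomial of bounded degree. By constructibility (see \cite[Appendix~B]{dFEM}), the log canonical threshold on $\cX_0$ of this discriminant is bounded away from zero. Lift the components of the projection to functions on $\cX$ that vanish on the section. Since $\cX$ is Cohen--Macaulay, the resulting map to $\AAA^n\times\AAA^1$ is \'etale locally finite and flat. On a general fiber, $\widehat{\cO}_{X,x}$ is a direct factor of the completed algebra of this map. Hence its rank is bounded, and its discriminant divides the restriction of the discriminant of the family. The semicontinuity of log canonical thresholds gives ii). For iii), take a divisor lying over the exceptional divisor of the blow-up of $0\in\AAA^n$.
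\end{proof}

We now introduce the varieties on which arcs will be moved.

\begin{definition}
A \emph{Fano triple} $(F,\eta,\phi)$ over a field of characteristic zero consists of a geometrically integral klt Fano variety $F$ of positive dimension, an $\RR$-form $\eta$, and an $\RR$-function $\phi$, such that
$$\dv\eta=-\sum_jd_jD_j,\qquad\dv\phi=\sum_je_jD_j,$$
and the following hold. The $D_j$ are nonzero reduced divisors without common components, each $\QQ$-linearly equivalent to a multiple of $-K_F$. All $d_j$ are positive, and $(F,\sum_jd_jD_j)$ is log canonical. The set $J_-=\{j\mid e_j<0\}$ is nonempty, and $d_j=1$ for $j\in J_-$.
\end{definition}

\begin{proposition}\label{escape}
Let $K=\kappa((t))$ be a $t$-field, and let $(F,\eta,\phi)$ be a Fano triple over a subfield $K_0\subset K$ that is finite over $\kappa(t)$. If $\gamma\in F(L)$ has finite weight, then there are points $\gamma'$ of $F$, with values in $t$-fields containing $K$, such that $\wt_{\gamma'}(\eta)\leq\wt_\gamma(\eta)$ and $\ord\phi(\gamma')$ is arbitrarily negative.
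\end{proposition}

It is essential here that no root of $t$ is adjoined.

\begin{proof}
Note first that the weight of $\eta$ is bounded below. Indeed, choose a projective simple normal crossings model over $\cO_K$. By log canonicity, for $C\gg 0$ the form $t^C\eta$ is locally a unit times a monomial with nonnegative exponents times a wedge of logarithmic differentials.

The cone $X=\Spec\bigoplus_{i\geq 0}H^0(F,-iK_F)$ is klt and Gorenstein, hence canonical. Let $\omega$ be a homogeneous generator of its canonical sheaf. Choose $m>0$ and homogeneous functions $\sigma_j$ whose divisors are $m$ times the cones over the $D_j$. If $s$ is a homogeneous rational function of degree one, then up to constants
$$\eta\wedge\frac{ds}{s}=\omega\prod_j\sigma_j^{-d_j/m},\qquad\phi=\prod_j\sigma_j^{e_j/m}.$$
The weight of $\eta\wedge ds/s$ at a point of $X$ is at least the weight of $\eta$ at its image in $F$. Equality holds for the lift of $\gamma$ given by $s=ct^b$, with $c$ an indeterminate and $b\gg0$. We denote this lift again by $\gamma$. For a point $\gamma'$ of $X$, put $\nu_j=(\ord\sigma_j(\gamma')-\ord\sigma_j(\gamma))/m$. It suffices to find, for arbitrarily large $q$, a point $\gamma'$ such that
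\begin{equation}\label{goal}
\wt_{\gamma'}(\omega)\leq\wt_\gamma(\omega)+q,\qquad\nu_j\geq 0\ \text{ for all }j,\qquad\sum_{j\in J_-}\nu_j\geq q.
\end{equation}
Indeed, we then have $\wt_{\gamma'}(\eta)\leq\wt_\gamma(\eta)-\sum_{j\notin J_-}d_j\nu_j$. The lower bound for the weight shows that the $\nu_j$ with $j\notin J_-$ are bounded independently of $q$. Hence $\sum_je_j\nu_j$ tends to $-\infty$.

We use the notation of Appendix~A, with ground field $\kappa$. Regard $X$ as a variety over $\kappa(t)$. Choose a homogeneous Noether normalization $x$ and a homogeneous primitive element $y$ (see Remark~\ref{primitive}). After clearing denominators in $t$ we get a model $\cX\to\AAA^1$, with generic fiber $X$ and with a $\Gm$-action, on which $J=dx/\omega$ and the $\sigma_j$ are regular. Let $h_0$ be $t$ times the norm of $J\prod_j\sigma_j$. Since $b\gg 0$, the point $\gamma$ is an arc of $\cX$ at $0$.

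Let $l$ be a large multiple of the degree given by Theorem~\ref{cone} for the geometric generic fiber. Let $\zeta_0\in\cD$ be the point defined by the arc $t^l\cdot\gamma$. Its polynomial $P$ is a power of $t$. Consider the wedge $(t-\lambda)^l\cdot\gamma(t)$. Its geometric generic fiber has two arcs. The arc at $0$ is a unit multiple of $\gamma$. The arc at $\lambda$ is $(t-\lambda)^l$ times an arc centered at the generic point of $X$. A free map of degree $l$ passes through this point, so by Remark~\ref{radial} the second arc deforms to a collection of regular arcs. By Lemma~\ref{specialization}, the sum of the orders of $\prod_{j\in J_-}\sigma_j^{1/m}$ along these arcs is
$$q=\frac lm\sum_{j\in J_-}\deg\sigma_j.$$
We apply Lemma~\ref{dimension}~ii) and Remark~\ref{deformations} to the configuration formed by these regular arcs and the arc at $0$. We obtain an irreducible closed subset $M\subseteq\cD$ containing $\zeta_0$, with
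$$\codim M\leq\wt_\gamma(\omega)+\iota,$$
where $\iota$ is the total order of $J$, which is constant on $M$. At the generic point of $M$, the $\sigma_j$ have the same orders along the arc at $0$ as along $\gamma$, and all the other arcs are regular.

The cone over $\sum_{j\in J_-}D_j$ is Cartier on the smooth locus. Therefore at most $q$ of these other arcs meet it. On a finite irreducible cover $M'$ of $M$, the corresponding roots of $P$ are regular functions, and they vanish over $\zeta_0$. Let $T\subseteq M$ be the image of a component of their common zero locus that contains a point over $\zeta_0$. By Krull's theorem, $\codim T\leq\codim M+q$.

Let $\gamma'$ be the arc at $0$ attached to $T$ in Lemma~\ref{dimension}~i). The last two conditions in (\ref{goal}) follow from Lemma~\ref{specialization}. Since $\zeta_0\in T$, every root $p\neq 0$ at the generic point of $T$ is transcendental over $\kappa$. Hence the arc at $p$ lies where $\cX$ is canonical and $\omega\wedge dt$ generates its canonical sheaf. This form is regular on a resolution. Evaluating it on $\partial_1,\ldots,\partial_n,\partial/\partial t$ gives $\mu_p\geq\ord_pJ$. It follows that
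$$\wt_{\gamma'}(\omega)+\iota\leq\sum_p\mu_p\leq\codim T\leq\wt_\gamma(\omega)+\iota+q.$$
Finally, an element that is algebraic over $\kappa(t)$ does not vary in a deformation of an arc at $0$. Thus $\gamma'$ induces the given embedding of $K_0$. This proves (\ref{goal}).
\end{proof}

Fano triples will arise from degenerations, as follows. We use the Minimal Model Program \cite{BCHM} over fields containing $k$. This reduces to the usual relative case by spreading out over $k$.

\begin{proposition}\label{mmp}
Given positive integers $d$ and $r$ and positive real numbers $c_1,\ldots,c_s$, there is $\epsilon\in(0,1)$ with the following property. Let $K'\supseteq k$ be a field, $C$ a smooth curve over $K'$, and $\tau$ a local parameter at a rational point $0$. Let $\cY$ be a normal affine variety of dimension $d+1$ dominating $C$, and let $\phi=\prod_jf_j^{c_j}$ with $f_j\in\cO(\cY)$. Let $\omega$ be an $\RR$-form on $\cY$, and $S$ a divisor over $\cY$ lying over $0$, with $\ord_S\tau=1$. Assume that:
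\begin{enumerate}
\item[a)] the pole order of $\omega$ lies in $\frac1r\ZZ_{\geq 0}$ along every horizontal prime divisor of $\cY$, and is at least $1$ along every component of the fiber over $0$;
\item[b)] the pole order of $\omega/\phi^{1-\epsilon}$ along $S$ is less than $1$;
\item[c)] the residue $\eta_S$ of $\omega/\phi$ has pole order at most $1$ along every divisor over $S$.
\end{enumerate}
Here the residue $\eta_S$ and the restriction $\phi_S$ of $\phi$ are taken after multiplying by the appropriate real powers of $\tau$. Then there are a field $K'\subseteq K''\subset K'(S)$ and a Fano triple $(F,\eta_F,\phi_S)$ over $K''$ such that $K''(F)=K'(S)$ and $\eta_S=d\xi\wedge\eta_F$, where $\xi$ is a transcendence basis of $K''/K'$.
\end{proposition}

\begin{proof}
We shrink $C$ around $0$ as needed. Let $\Lambda=\sum_j\ZZ_{\geq 0}c_j$. We take $\epsilon$ so small that for $b\in\frac1r\ZZ_{\geq0}$ and $g\in\Lambda$, the inequality $b+(1-\epsilon)g<1$ implies $b+g\leq 1$. Two further conditions on $\epsilon$ appear below.

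Take a projective log resolution on which $S$ is a divisor. For a horizontal nonexceptional prime divisor $D$, let $b_D$ be the pole order of $\omega$, and put $g_D=\ord_D\phi$. Call $D$ \emph{fractional} if $b_D+(1-\epsilon)g_D<1$. Let $\Sigma$ be the reduced divisor consisting of the exceptional divisors, the divisors over $0$, and the horizontal divisors that are not fractional. With sums over the fractional $D$, put
$$G=\sum g_DD,\qquad\Theta_u=\Sigma+\sum b_DD+(1-u)G\quad(0\leq u\leq 1).$$

Run a $(K+\Theta_\epsilon)$-MMP over $\cY$ with scaling of an ample divisor $H$. Since $\cY$ is affine, we may represent the class of $H$ by an anti-effective divisor. By a) and b), for small $\lambda>0$ the divisor $\dv(\omega/\phi^{1-\epsilon})+\Theta_\epsilon+\lambda H$ has anti-effective push-forward to $\cY$ and positive coefficient along $S$. It becomes nef after finitely many steps, so the negativity lemma shows that $S$ gets contracted. We pass to the $\QQ$-factorial dlt model from which $S$ is contracted, keeping the notation. Let $F_0$ be the generic fiber of the Stein factorization of the contraction restricted to $S$. Define $\Theta_{u,F_0}$ by adjunction. The pair $(F_0,\Theta_{\epsilon,F_0})$ is dlt, and $-(K_{F_0}+\Theta_{\epsilon,F_0})$ is ample.

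Let $\Xi=-(\dv\eta_S)|_{F_0}$, so that $K_{F_0}+\Xi\sim_\RR0$. On the total space, $\Theta_0+\dv(\omega/\phi)$ is supported on $\Sigma$. Hence $\Theta_{0,F_0}-\Xi$ is supported on $\Sigma'=(\Sigma-S)|_{F_0}$. The components of $\Sigma'$ come from log canonical centers of a dlt pair. Thus they are not contained in $G$, and they have coefficient $1$ in $\Theta_{0,F_0}$. By c), we conclude that $\Theta_{0,F_0}\geq\Xi$. Therefore $K+\Theta_0$ is nonnegative on the contracted ray, $G$ is positive on it, and $K_{F_0}+\Theta_{u,F_0}\equiv 0$ for some $u\in[0,\epsilon)$.

The log canonical threshold of $G$ with respect to $\Theta_1$ is at least $1-\epsilon$. By ACC for log canonical thresholds \cite[Theorem~1.1]{HMX}, it is at least $1$ if $\epsilon$ is small. Hence $(F_0,\Theta_{u,F_0})$ is log canonical. Its coefficients have the form
$$\frac{m-1+b+(1-u)g}{m},\qquad m\in\ZZ_{>0},\ b\in\tfrac1r\ZZ_{\geq0},\ g\in\Lambda,$$
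and at least one of them has $g>0$. Recall that numerically trivial projective log canonical pairs of bounded dimension with coefficients in a DCC set have coefficients in a finite set \cite[Theorem~1.5]{HMX}. If positive values of $u$ could decrease to $0$, the above coefficients would form a DCC set. Those that occur would then form a finite set, which allows only finitely many values of $u$. It follows that $u=0$ if $\epsilon$ is small in terms of $d$, $r$ and the $c_j$. In this case $\Xi=\Theta_{0,F_0}$ is effective and $(F_0,\Xi)$ is log canonical.

The divisor of $\phi_S$ on $F_0$ is the sum of $G|_{F_0}\neq0$ and of a divisor supported on $\Sigma'$. Hence it is nonzero and supported on $\Xi$, and its polar part $H'$ is nonzero and supported on $\lfloor\Xi\rfloor$. The variety $F_0$ is of Fano type. On a small $\QQ$-factorialization, a $(-H')$-MMP ends with a Mori fiber space on which $H'$ is relatively ample. Its generic fiber $F$ is a $\QQ$-factorial klt Fano variety of Picard number one. All steps are crepant for $K+\Xi$ and extract no divisors, so we obtain a Fano triple on $F$.
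\end{proof}

\section{The limit construction}

We fix $n$ and $v$, the integers $r$ and $N$ of Lemma~\ref{projection}, and positive real numbers $c_1,\ldots,c_s$. This section is devoted to the following statement.

\begin{proposition}\label{descent}
For $i\geq1$, let $(X_i,o_i)$ be an $n$-dimensional klt germ of volume at least $v$. Let $\phi_i=\prod_jf_{i,j}^{c_j}$, with $f_{i,j}\in\cO_{X_i,o_i}$, be such that $(X_i,\dv\phi_i)$ is log canonical. Let $E_i$ be divisors with center $o_i$ such that $a_i=a_{E_i}(X_i,\dv\phi_i)$ is bounded and $\ord_{E_i}\phi_i\to\infty$. Then for infinitely many $i$ there is an arc $\gamma_i'$ through $o_i$ such that
$$\wt_{\gamma_i'}(\omega_i/\phi_i)\leq a_i\quad\text{and}\quad\ord\phi_i(\gamma_i')<\ord_{E_i}\phi_i.$$
\end{proposition}

Let $\gamma_i\in X_i(\cO_{L_i})$ be the arc attached to $E_i$ by Lemma~\ref{arcs}, and put $A_i=\lceil\ord_{E_i}\phi_i\rceil$. We fix a nonprincipal ultrafilter. Limits and assertions about sequences are understood along this ultrafilter, and we often omit the index $i$. A sequence $\ell=(\ell_i)$ of real numbers is \emph{moderate} if $[\ell]:=\lim\ell_i/A_i$ is finite, and \emph{small} if $[\ell]=0$.

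Choose parameters on $X_i$ as in Lemma~\ref{projection}, and write $\omega_i=dx_1\wedge\cdots\wedge dx_n/h_i^{1/r}$. Let $R_i$ be the completed local ring, $\Delta_i$ its discriminant, and $R_i^\vee$ its dual with respect to the trace form. Then $h_i\in R_i$ divides $\Delta_i^r$, and
\begin{equation}\label{different}
h_i\cdot(R_i^\vee)^r\subseteq R_i.
\end{equation}
The orders of $\Delta_i$, $h_i$ and $f_{i,j}$ along $\gamma_i$ are moderate. The weight of $dx_1\wedge\cdots\wedge dx_n$ is moderate and at least $A_i-1$.

Choose a maximal subcollection $z$ of the parameters such that the weight of $dz$ is small. Rename the remaining ones $x=(x_1,\ldots,x_d)$, and note that $d\geq1$. Let $K_i$ be the completion of the algebraic closure of $k((t))(z(\gamma_i))$ in $L_i$. By Lemma~\ref{fubini}~i), none of the $\wt_{K_i}(dx_l)$ is small. Let $\epsilon$ be given by Proposition~\ref{mmp}. By Lemma~\ref{fubini}~ii), there is a real number $c$ with $0<dc<\epsilon$ such that along $\gamma_i$
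\begin{equation}\label{ball}
x=b_i+t^{\rho_i}x',\qquad\rho_i=\lfloor cA_i\rfloor,\quad b_i\in t\cO_{K_i}^d,\quad x'\in\cO_{L_i}^d.
\end{equation}
From now on $z$ stays fixed, and weights of forms in $x'$ are taken over $K_i$.

Let $K^*$ be the ultraproduct of the $K_i$. The elements of $K^*$ whose order is bounded below by a moderate sequence form a henselian valuation ring. Choose in it a field of representatives $\KK\supseteq k$ of its residue field. The function $w=[\ord]$ is a valuation on $\KK$ with value group $\RR$. It is complete, by the countable saturation of ultraproducts. Let $V$ be its valuation ring, let $\pi\in V$ satisfy $w(\pi)=1$, and let $K'\subset V$ be a field of representatives of the residue field, with $K'\supseteq k$.

For any sequence of $t$-fields $L_i\supseteq K_i$, with ultraproduct $L^*$, let $\cO\subset L^*$ consist of the elements whose order is bounded below by a small sequence. This is a henselian valuation ring dominating $V$. We denote its maximal ideal by $\frn$. When we speak of an \emph{$\cO$-point}, we allow any choice of the $L_i$. Orders and weights at such a point are sequences of numbers, computed for each $i$.

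\begin{remark}\label{perturb}
Let $U$ be a scheme with \'etale coordinates $u$ over a subring of $\cO$, let $\gamma\in U(\cO)$, and fix finitely many units on $U$. There is a small $\ell$ such that every $u'$ with $\ord(u'-u(\gamma))\geq\ell$ is the coordinate vector of an $\cO$-point at which these units have the same orders as at $\gamma$. This is Hensel's lemma in each $L_i$: the orders of the finitely many coefficients and coordinates involved are bounded below by a small sequence, and the Jacobian and the units have small order.
\end{remark}

We first replace the germs $X_i$ by one algebraic object.

\begin{lemma}\label{algebraic}
There are an \'etale $V[x']$-algebra $\cE$, a finite free $\cE$-algebra $B$ with discriminant $\Delta$, elements $h,f_j\in B$ satisfying $h(B^\vee)^r\subseteq B$, and an $\cO$-point $\gamma$ of $\Spec B$, with the following properties. Put $\phi=\prod_jf_j^{c_j}$ and $\eta=dx'/(h^{1/r}\phi)$.
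\begin{enumerate}
\item[i)] The orders of $\Delta$, $h$ and $f_j$ at $\gamma$ are those of $\Delta_i$, $h_i$ and $f_{i,j}$ along $\gamma_i$. Moreover, $[\ord\phi(\gamma)]=1$ and $[\wt_\gamma(\eta)]=-dc$.
\item[ii)] Let $\gamma'$ be an $\cO$-point of finite weight at which $\Delta$, $h$ and the $f_j$ have the same values of $[\ord]$ as at $\gamma$. Then there are arcs $\gamma_i'$ through $o_i$ with
$$\wt_{\gamma_i'}(\omega_i/\phi_i)-a_i=\wt_{\gamma'}(\eta)-\wt_\gamma(\eta),\qquad\ord\phi_i(\gamma_i')=\ord\phi(\gamma').$$
\end{enumerate}
\end{lemma}

\begin{proof}
The substitution (\ref{ball}), with $z=z(\gamma_i)$, turns a sequence of power series in $k[[z,x]]$ into a series in $x'$ whose coefficients of degree $m$ have order at least $m\rho$. This defines a ring homomorphism from the ring of such sequences to the Tate algebra $V\langle x'\rangle$. We may assume that the rank of $R_i$ is constant. Choose bases containing $1$. The axioms of a commutative algebra and the inclusion (\ref{different}) are polynomial equations in the structure constants, the coordinates of $h_i$, and finitely many auxiliary series. Here we use that the dual basis is $\Delta_i^{-1}$ times the adjugate of the trace matrix applied to the basis. We regard the coordinates of the $f_{i,j}$ as further unknowns. We thus get a solution in $V\langle x'\rangle$ of a finite system of polynomial equations.

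This solution can be approximated, modulo any power $\pi^Q$, by a solution in the henselization of $V[x']$ along $(\pi)$. Indeed, the homomorphism $\KK[x']\to\KK\langle x'\rangle$ is regular, so by Popescu's theorem \cite{Pop} the solution factors through a smooth $\KK[x']$-algebra. For a smooth affine scheme, the points with values in the henselization are dense in the points with values in the completion, after inverting $\pi$ in both rings \cite[Proposition~5.4.21]{GR}. A sufficiently close approximation of an integral solution is integral. It is defined over an \'etale $V[x']$-algebra $\cE$ with $\cE/\pi\cE=(V/\pi V)[x']$. This gives $B$, $h$ and the $f_j$.

By Hensel's lemma, the $\cO$-points of $\Spec\cE$ correspond to the vectors $x'\in\cO^d$. For such a vector we have $b_i+t^{\rho_i}x'\in t\cO_{L_i}^d$. Thus $R_i$ and $B$ specialize to two finite free $\cO_{L_i}$-algebras, whose structure constants and marked elements are congruent modulo $t^{(Q-1)A_i}$. A homomorphism from either algebra to $\cO_{L_i}$ has the form $y\mapsto\operatorname{Tr}(ey)$. Here $e$ is an idempotent of trace one in the generic fiber, and its coordinates have order at least $-\ord\Delta$. In the other algebra $e$ is an approximate idempotent. If $Q$ is large compared with $[\ord\Delta]$, the iteration $e\mapsto3e^2-2e^3$ converges to a nearby idempotent of trace one. The loss of accuracy is at most a fixed multiple of $\ord\Delta$.

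We choose $Q$ large compared with the values of $[\ord]$ on $\Delta_i$, $h_i$, $f_{i,j}$ along $\gamma_i$. Points with these values can then be transferred in both directions, keeping $x'$ and the orders of all these functions. Let $\gamma$ be the transfer of $(\gamma_i)$. By Lemma~\ref{fubini}~i), corresponding points satisfy
$$\wt_{\gamma_i'}(\omega_i/\phi_i)=\wt(dz)+d\rho_i+\wt_{\gamma'}(\eta).$$
Since $a_i$ and $\wt(dz)$ are small, both assertions follow.
\end{proof}

Since the pairs $(X_i,\dv\phi_i)$ are log canonical, every $\gamma'$ as in ii) satisfies
\begin{equation}\label{lower}
\wt_{\gamma'}(\eta)\geq\wt_\gamma(\eta)-a_i.
\end{equation}
The same proof gives this inequality when a fixed root of $t$ is adjoined to all fields, with the normalization $\ord t=1$.

\begin{lemma}\label{residue}
There are a smooth $K'$-variety $S$ of dimension $d$, an $\RR$-form $\eta_S$ and an $\RR$-function $\phi_S$ without zeros or poles on $S$, and a point $\gamma_S\in S(\cO)$ whose reduction modulo $\frn$ is the generic point, with the following properties.
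\begin{enumerate}
\item[i)] Every $\cO$-point of $S$ of finite weight gives a point as in Lemma~\ref{algebraic}~ii), and $\gamma_S$ gives $\gamma$. Under this correspondence the weights of $\eta_S$ and $\eta$ differ by a constant, and so do the orders of $\phi_S$ and $\phi$.
\item[ii)] The conclusion of Proposition~\ref{mmp} holds for $(S,\eta_S,\phi_S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent{\bf Step 1}. \emph{The valuation defined by $\gamma$.} Every nonzero polynomial over $\KK$ has moderate order at $x'(\gamma)$. Indeed, suppose that one does not. Applying derivations, and using that $\wt_\gamma(dx')$ is moderate, we see that neither do its partial derivatives. Induction on the degree gives a contradiction. Therefore $\gamma$ embeds in $L^*$ the function field $M$ of a component of $\Spec(B\otimes_V\KK)$, and $w=[\ord]$ is a real valuation on $M$. Its value group is that of $\KK$. We claim that its residue field has transcendence degree $d$ over $K'$.

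Let $M_l$ be the algebraic closure of $\KK(x_1',\ldots,x_l')$ in the henselization of $M$. In residue characteristic zero, an algebraic extension with the same value group is ind-\'etale on valuation rings. Consider the extension $M_{l-1}\subset M_{l-1}(x_l')$. Given finitely many polynomials in $x_l'$, there are $\alpha_l,\beta_l\in M_{l-1}$ such that $u_l=(x_l'-\alpha_l)/\beta_l$ is a $w$-unit, and each of the polynomials is an element of $M_{l-1}$ times a polynomial in $u_l$ that has integral coefficients and is a $w$-unit. If $w(x_l'-\alpha)$ attains its maximum for $\alpha\in M_{l-1}$, this holds because we have a Gauss valuation. Otherwise it follows from Kaplansky's theory \cite{Kap}: the field $M_{l-1}$ has no proper immediate algebraic extension, so $x_l'$ is a pseudo-limit of a sequence of transcendental type.

Apply this for $l=d,d-1,\ldots,1$. We find a scheme $U$ over $\Spec B$, with \'etale coordinates $u$ over $V$, through which $\gamma$ factors. On $U$ each of $\Delta$, $h$, $f_j$, and $dx'/du=\beta_1\cdots\beta_d$ is an element of $\KK$ times a unit. Use Remark~\ref{perturb} with $u'=u(\gamma)+t^\ell\theta$, where $\theta$ is a vector of indeterminates. At the resulting point, the weight of $du$ is small. By (\ref{lower}), $\wt_\gamma(du)$ is small as well. If a nonzero polynomial over $K'$ took at $u(\gamma)$ a value in $\frn$, then so would its partial derivatives, and this leads to a contradiction as before. The claim follows.

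\smallskip
\noindent{\bf Step 2}. \emph{The variety $S$.} Choose now $u\in M^d$ with algebraically independent residues. The valuation ring of $M$ is a localization of an \'etale algebra over the ring of the Gauss valuation of $\KK(u)$. Hence we may choose $U$ as in Step~1 such that, in addition, its generic fiber is open in $\Spec(B\otimes_V\KK)$, its special fiber $S$ is irreducible, and $\gamma$ reduces to the generic point of $S$. Define $\eta_S$ and $\phi_S$ by removing the constant factors and reducing the units.

The schemes $U$ and $S\times_{K'}V$ are \'etale over $\AAA^d_V$ and have the same special fiber. Their $\cO$-points therefore correspond, with the same coordinates $u$. A unit and its reduction take values that are congruent modulo $\frn$, so these values have the same order. This proves i).

We check that $\eta_S$ satisfies condition c) of Proposition~\ref{mmp}. Suppose that it has a pole of order $1+\alpha>1$ along a divisor on a smooth model. Choose a general closed point of this divisor, and local coordinates $y$ centered at it, such that the divisor is $y_1=0$. This point becomes rational after adjoining a fixed root of $t$. By Remark~\ref{perturb} there are $\cO$-points of $S$ with $y_1=t^{m\ell}\theta_1$ and $y_l=t^\ell\theta_l$ for $l>1$. Here $\ell>0$ is small but sufficiently large, the $\theta_l$ are indeterminates, and $m$ is any positive integer. The weight of $\eta_S$ at such a point is at most $(d-m\alpha)\ell$ plus a fixed small sequence. For large $m$ and $\ell$, this contradicts (\ref{lower}).

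\smallskip
\noindent{\bf Step 3}. \emph{Specialization to a curve.} All the data, including $\cE$, $B$, $U$, and the identities expressing $h(B^\vee)^r\subseteq B$, are defined over a finitely generated $K'$-subalgebra $V_0\subset V$. Let $\pi_0$, $\pi_h$ and $\pi_j$ be the constant factors of $dx'/du$, $h$ and $f_j$ on $U$. By Lemma~\ref{algebraic}~i),
\begin{equation}\label{positive}
w(\pi_0)-\frac{w(\pi_h)}{r}-(1-\epsilon)\sum_jc_jw(\pi_j)=\epsilon-dc>0.
\end{equation}
Choose a dense open subset of $\Spec V_0$ over which all constant factors are invertible and $U\to\Spec B$ is an open immersion. Take a log resolution of its complement. The center of $w$ on the resolution is a $K'$-rational point. In suitable local coordinates $y$ at this point, the constant factors are units times monomials. Choose positive integers $m_l$ nearly proportional to the $w(y_l)$. The equations $y_l=\tau^{m_l}$ define a smooth pointed curve $(C,0)$ mapping to $\Spec V_0$, such that the left side of (\ref{positive}) stays positive when $w$ is replaced by $\ord_\tau$.

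After base change to $C$, the fiber of $U$ over $0$ is still $S$. Let $\cY$ be the normalization of the component of $\Spec B$ dominated by the component of $U$ that contains $S$. Put
$$\omega=h^{-1/r}\,dx'\wedge\frac{d\tau}{\tau}.$$
The trace dual of the normalization is contained in $B^\vee$. Hence $\dv h$ is at least $r$ times the ramification divisor of $\cY\to\Spec\cE$, which gives condition a) of Proposition~\ref{mmp} along the horizontal divisors. Since $\cY$ is finite over a scheme that is \'etale over $\AAA^d\times C$, the form $dx'\wedge d\tau/\tau$ has a simple pole along each component of the fiber over $0$. This gives the rest of a). Condition b) is (\ref{positive}), and c) was checked in Step~2. Therefore Proposition~\ref{mmp} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
The point $\gamma_S$ embeds $K'(S)=K''(F)$ in $\cO$. Let $K_i''$ be the completion of the algebraic closure of $K_i(\xi)$ in $L_i$. Then $K''$ lies in the ultraproduct of the $K_i''$, and $\gamma_S$ defines an $\cO$-point $\gamma_F$ of $F$. On $F$ we take weights over $K_i''$. Let $F^\circ\subseteq F$ be a nonempty open subset with \'etale coordinates that maps to $S$. By Lemmas~\ref{fubini}, \ref{algebraic} and \ref{residue}, it suffices to find $\gamma''\in F^\circ(\cO)$ such that
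\begin{equation}\label{better}
\wt_{\gamma''}(\eta_F)\leq\wt_{\gamma_F}(\eta_F),\qquad\ord\phi_S(\gamma'')<\ord\phi_S(\gamma_F).
\end{equation}

The Fano triple and $F^\circ$ are defined over a subfield $k(T)\subseteq K''$ that is finitely generated over $k$. They spread out over a $k$-variety $T$. Write $K_i''=\kappa_i((t))$, and replace a transcendence basis of $k(T)$ by sequences of Laurent polynomials that are congruent to it modulo $\frn$. By Hensel's lemma we obtain a second embedding of $k(T)$, congruent to the first, which is given by points of $T$ that are algebraic over $\kappa_i(t)$. The $\cO$-points of $F^\circ$ for the two embeddings correspond, with the same coordinates, orders and weights. We may thus use the second embedding. Proposition~\ref{escape}, applied for each $i$, now gives a point $\gamma'\in F(L^*)$ satisfying the inequalities (\ref{better}).

It remains to move $\gamma'$ into $F^\circ(\cO)$. Take a projective log resolution of $F$, of the divisors of the triple, and of $F\smallsetminus F^\circ$. On it $\gamma'$ is an $\cO$-point. Let $y_1,\ldots,y_m$ define the boundary components through its reduction modulo $\frn$, and complete them by $y'$ to a system of coordinates. Up to units,
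$$\eta_F=\prod_ly_l^{\alpha_l}\cdot\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_m}{y_m}\wedge dy',\qquad\phi_S=\prod_ly_l^{\beta_l},$$
and $\alpha_l\geq0$ by log canonicity. The orders $n_l=\ord y_l(\gamma')$ exceed every small sequence. Choose small but sufficiently large sequences of integers $n_l'$. By Remark~\ref{perturb} there is a point $\gamma''$ with coordinates $t^{n_l'-n_l}y_l(\gamma')$ and $y'(\gamma')$, at which the units have unchanged orders. This point lies in $F^\circ(\cO)$. The logarithmic differentials are unchanged, so $\wt_{\gamma''}(\eta_F)\leq\wt_{\gamma'}(\eta_F)$. If all $\beta_l\geq 0$, then also $\ord\phi_S(\gamma'')\leq\ord\phi_S(\gamma')$. If some $\beta_l<0$, we increase that $n_l'$, keeping it small, until $\ord\phi_S(\gamma'')$ is less than the small sequence $\ord\phi_S(\gamma_F)$. In both cases (\ref{better}) holds.
\end{proof}

\section{Proof of the main result}

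We may discard the factors of an $\RR$-ideal that do not vanish at the given point. With this convention, Lemma~\ref{projection}~iii) shows that for the log canonical pairs under consideration, both the minimal log discrepancy and the sum of the exponents are at most $Nn$.

\begin{proof}[Proof of Theorem~\ref{bounded}]
Suppose that no $\ell$ works for a sequence $(X_i,x_i,\frA_i)$. The number of factors of $\frA_i$ is bounded, so we may assume that their exponents do not depend on $i$. Among the divisors computing $\mld_{x_i}(X_i,\frA_i)$, choose $E_i$ with $\ord_{E_i}(\frA_i)$ minimal. This is possible because these orders lie in a discrete set. After passing to a subsequence, we have $\ord_{E_i}(\frA_i)\to\infty$.

Let $\mu_i$ be a log resolution of $\frA_i\cdot\frm_{x_i}$ on which $E_i$ appears. Fix an integer $m>\max I$. Replace each factor $\fra^c$ of $\frA_i$ by $(f_1\cdots f_m)^{c/m}$, where the $f_l$ are general linear combinations of generators of $\fra$, and call the product $\phi_i$. By Bertini's theorem, $\mu_i$ is a log resolution of $(X_i,\dv\phi_i)$, and this pair is log canonical. Moreover, $\phi_i$ and $\frA_i$ have the same order along each component of $\mu_i^{-1}(x_i)$.

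By Proposition~\ref{descent} and Lemma~\ref{arcs}~ii), for some $i$ there is such a component $E$ with
$$a_E(X_i,\frA_i)\leq\mld_{x_i}(X_i,\frA_i),\qquad\ord_E(\frA_i)<\ord_{E_i}(\frA_i).$$
This contradicts the choice of $E_i$.
\end{proof}

The passage from boundedness to ACC follows the argument of \cite{MN} and \cite{Kaw1}.

\begin{proof}[Proof of Theorem~\ref{main}]
We start with an observation. Let $(X_i,\mathfrak{C}_i)$ be log canonical pairs on germs $(X_i,x_i)$ as in the theorem, with exponents in a DCC set. After passing to a subsequence, the number of factors is constant and each sequence of exponents is nondecreasing and convergent. Let $\mathfrak{C}_i'$ be obtained by replacing the exponents by their limits. The log canonical thresholds of the $\mathfrak{C}_i'$ have lower limit at least $1$, and they lie in an ACC set by \cite{HMX}. Hence $(X_i,\mathfrak{C}_i')$ is log canonical for $i\gg 0$.

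By Theorem~\ref{bounded}, its minimal log discrepancy is computed by a divisor $E_i$ with $A_{X_i}(E_i)\leq\ell$. The orders of all factors along $E_i$ are then bounded integers, and $A_{X_i}(E_i)\in\frac1r\ZZ$. Thus we may assume that $\mld_{x_i}(X_i,\mathfrak{C}_i')=m$ is independent of $i$. We obtain
\begin{equation}\label{squeeze}
m\leq\mld_{x_i}(X_i,\mathfrak{C}_i)\leq a_{E_i}(X_i,\mathfrak{C}_i),\qquad\lim_{i\to\infty}a_{E_i}(X_i,\mathfrak{C}_i)=m.
\end{equation}
In particular, the sequence $\mld_{x_i}(X_i,\mathfrak{C}_i)$ is not strictly increasing. This proves ii).

For i), suppose that the thresholds $c_i=a\text{-}\lct_{(X_i,\frB_i),x_i}(\frA_i)$ are positive and strictly increasing. They are bounded, and we denote their limit by $c$. Apply the observation to $\mathfrak{C}_i=\frB_i\cdot\frA_i^{c_i}$, choosing the subsequence so that the exponents of $\frA_i$ are also nondecreasing. By (\ref{squeeze}) we have $m\geq a$. The exponents of $\frB_i\cdot\frA_i^c$ are at most those of $\mathfrak{C}_i'$. Hence $\mld_{x_i}(X_i,\frB_i\cdot\frA_i^c)\geq a$, and so $c_i\geq c$, a contradiction.

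For iii), we may assume that $(X,B)$ is log canonical. Let $X'\to X$ be a small $\QQ$-factorialization, and $B'$ the transform of $B$. Let $Z\subset X'$ be the center of a divisor computing $\mld_x(X,B)$. For a general closed point $y\in Z$ we have
$$\mld_x(X,B)=\mld_y(X',B')-\dim Z$$
by \cite[Proposition~2.1]{Amb1}. The normalized volume does not decrease under a crepant birational morphism \cite{LX}, so $\nvol(y,X')\geq v$. By Lemma~\ref{projection}~i), $B'$ is given at $y$ by a $\frac1r\Gamma$-ideal. Therefore ii) shows that $\mld_x(X,B)$ lies in a finite union of translates of an ACC set.
\end{proof}

\appendix

\section{A finite-dimensional model for deformations of arcs}

The construction below is a version of Drinfeld's \cite{Dr}. Let $g_0\in k[t,x,y]$, where $x=(x_1,\ldots,x_n)$, be irreducible and monic in $y$. Let $\cX$ be the normalization of the hypersurface $g_0=0$. Given a nonzero $h_0\in k[t,x]$, we put $g=h_0g_0$ and $\delta=\partial g/\partial y$. The map $t\colon\cX\to\AAA^1$ is smooth where $\delta\neq 0$.

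Let $\kappa$ be an algebraically closed extension of $k$, and $p\in\kappa$. An \emph{arc at $p$} is a morphism $\Spec\kappa[[t-p]]\to\cX$ over $\AAA^1$ along which $\delta\neq0$. It is \emph{regular} if its center lies in the smooth locus of $\cX\to\AAA^1$. A \emph{wedge} is a morphism $\Spec\kappa[[\lambda,t-p]]\to\cX$ over $\AAA^1$ whose restriction to $\lambda=0$ is an arc. Its \emph{generic arcs} are the induced arcs, over $\overline{\kappa((\lambda))}$, at the roots of the Weierstrass polynomial of $\delta$.

For $e\geq 1$, let $\cD=\cD_e$ be the $k$-scheme of finite type whose $R$-points are the triples $(P,x,y)$, with $P\in R[t]$ monic of degree $e$, $x\in(R[t]/P^3)^n$, and $y\in R[t]/P^2$, such that
$$\delta(x,y)\in P\cdot(R[t]/P)^\times\quad\text{and}\quad g(x,y)\equiv0\pmod{P^3}.$$
The second condition makes sense because of the first. We represent $x$ by polynomials of degree less than $3e$. For $T\subseteq\cD$, we put $\codim T=3en-\dim T$.

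For every lift $\tilde x$ of $x$ to the $P$-adic completion of $R[t]$, Hensel's lemma gives a unique lift $\tilde y$ of $y$ with $g(\tilde x,\tilde y)=0$. Thus a $\kappa$-point of $\cD$, together with a lift, defines an arc at each root of $P$. Similarly, a $\kappa[[\lambda]]$-point defines wedges, and their special arcs may be taken to come from any prescribed lift. Conversely, deformations over $\kappa[[Y_1,\ldots,Y_m]]$ of all the arcs of a point define a morphism $\Spec\kappa[[Y]]\to\cD$, by Weierstrass preparation and truncation.

\begin{lemma}\label{specialization}
Let $u\in\cO(\cX)$ divide a power of $\delta$. The order of $u$ along the special arc of a wedge is the sum of its orders along the generic arcs. The centers of the arcs of a point of $\cD$, and the orders of $u$ along them, do not depend on the lift. The sum of these orders is locally constant on $\cD$.
\end{lemma}

\begin{proof}
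The first assertion is Weierstrass preparation. Two lifts are joined by an affine line of lifts, along which the roots of $\delta$ do not move and the centers stay in a finite fiber of the normalization. This gives the second assertion. The last one holds because every specialization in $\cD$ is realized by a $\kappa[[\lambda]]$-point.
\end{proof}

\begin{lemma}\label{dimension}
\begin{enumerate}
\item[i)] Let $T\subseteq\cD$ be irreducible and closed. Consider the arcs given by its generic point and the lift $\tilde x=x+P^3c$, where $c$ is a vector of indeterminates, over $\kappa=\overline{k(T)(c)}$. For a root $p$ of $P$, let $\mu_p$ be the minimum of $\ord_p\det(\partial_i\tilde x_j)$, over all $k$-derivations $\partial_1,\ldots,\partial_n$ of $\kappa$, extended by $\partial_it=0$. Then $\codim T\geq\sum_p\mu_p$.
\item[ii)] Suppose that the arcs of a $\kappa$-point of $\cD$ are deformed over $\kappa[[Y]]$, with separate variables for distinct roots. Suppose also that, modulo $P^3$, the derivatives $\partial\tilde x/\partial Y_l$ at $Y=0$ span over $\kappa$ the image of $\bigoplus_p\cN_p$, for submodules $\cN_p\subseteq\kappa[[t-p]]^n$. Then the closure $T$ of the image of $\Spec\kappa[[Y]]\to\cD$ satisfies $\codim T\leq\sum_p\operatorname{colength}\cN_p$.
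\end{enumerate}
\end{lemma}

\begin{proof}
In i), the element $\tilde y$ is a root of $g_0(t,\tilde x,y)$, and the roots of $P$ are zeros of $h_0$ times the discriminant of this polynomial. Hence $\kappa$ is algebraic over the field generated by the coefficients of $\tilde x$. It follows that the vectors $\partial\tilde x$ form a $\kappa$-vector space $W$ of dimension $\dim T+n$. Its codimension in the space of vectors of polynomials of degree at most $3e$ is $\codim T$. The submodule $W_p\subseteq\kappa[[t-p]]^n$ that it generates contains $P^3\kappa[[t-p]]^n$ and has colength $\mu_p$. The polynomial vectors of degree at most $3e$ map onto $\bigoplus_p\kappa[[t-p]]^n/W_p$, with $W$ in the kernel. This proves i).

In ii), if a tangent vector at $Y=0$ is killed by the map to $\cD$, then the corresponding derivative of $\tilde x$ is divisible by $P^3$. Hence the differential of this map has rank at least $3en-\sum_p\operatorname{colength}\cN_p$. This rank is at most the generic rank of the differential, which is at most $\dim T$.
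\end{proof}

\begin{remark}\label{deformations}
We use two kinds of deformations in ii). A regular arc can be deformed freely in \'etale coordinates. Then $\cN_p$ is the image of the relative tangent module. Its colength is $\ord_p(dx/\omega)$, where $\omega$ generates the relative canonical sheaf.

For an arc $\gamma$ at $0$ of finite weight, choose derivations $\partial_i$ computing $\wt_\gamma(dx)$, and apply in succession the automorphisms $\exp(Y_{i,l}t^l\partial_i)$ of $\kappa[[t,Y]]$, for $0\leq l<3e$. These preserve the $t$-adic order of every function. In this case $\cN_0$ has colength $\wt_\gamma(dx)$.
\end{remark}

\begin{remark}\label{primitive}
If $X$ is an affine cone with an effective $\Gm$-action, then $x$ and $y$ can be taken homogeneous. Choose a system of parameters $x$, all of the same degree $w$, such that $X\to\AAA^n$ is not birational. For a general homogeneous rational function $s$ of degree one, $s^w/x_1$ generates the function field of $\Proj\cO(X)$ over that of $\PP^{n-1}$. We take for $y$ the product of $s$ with a homogeneous polynomial in $x$ of large degree that clears its denominators.
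\end{remark}

\section{Rational curves in the smooth locus of a klt cone}

In this appendix a \emph{klt cone} is a klt affine variety $X$ of dimension $n\geq 2$ whose coordinate ring is positively graded, the action of $\Gm$ being effective. A morphism $\rho\colon\AAA^2\smallsetminus\{0\}\to X_{\rm reg}$ that is homogeneous of degree $e$ is a \emph{free map of degree $e$} if $\rho^*T_X$ descends to a nef bundle on $\PP^1$. Composing with the $m$-th power map on both coordinates gives a free map of degree $me$.

\begin{theorem}\label{cone}
Let $X$ be a klt cone, and $Z$ an invariant closed subset of codimension at least two. There is $e>0$ such that a general point of $X$ is equal to $\rho(0,1)$ for some free map $\rho$ of degree $e$ avoiding $Z$.
\end{theorem}

Theorem~\ref{fano} is the case of the anticanonical cone, with $Z$ the union of the vertex and the cone over the singular locus. Indeed, outside $Z$ this cone is a $\Gm$-bundle over the smooth locus.

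We prove Theorem~\ref{cone} together with a local statement. Consider arcs on a normal variety $X$ whose generic point lies in $X_{\rm reg}$. Such an arc is \emph{smoothable} if, after a field extension, it is the restriction to $\lambda=0$ of a morphism $\Spec\kappa[[\lambda,t]]\to X$ that maps the punctured spectrum to $X_{\rm reg}$.

\begin{theorem}\label{local}
If $X$ is klt and $\gamma$ is an arc whose generic point lies in $X_{\rm reg}$, then $\gamma(t^m)$ is smoothable for some $m>0$.
\end{theorem}

We apply Appendix~A to $\cX=X\times\AAA^1$, with $X$ affine and $h_0=1$. A general projection makes $\delta$ nonzero along any given arc as above. Let $\cD^{\rm sm}$ be the union of the components of $\cD$ at whose generic points all arcs are regular. By the correspondence between wedges and $\kappa[[\lambda]]$-points, a point lies in $\cD^{\rm sm}$ if and only if all its arcs are smoothable. Since $\cD^{\rm sm}$ is closed, \emph{the special arc of a wedge is smoothable as soon as its generic arcs are}.

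We need three lemmas. In the first one, $B$ is the blow-up of $\Spec\kappa[[\lambda,t]]$ at the closed point, $E$ is the exceptional curve, and $B_0$ is the fiber $\lambda=0$.

\begin{lemma}\label{gluing}
Let $\cW\to B$ be smooth, separated, and of finite type. A section over $B_0$ extends to $B$ if the pull-back of $T_{\cW/B}$ to $E$ is nef.
\end{lemma}

\begin{proof}
The fiber $B_0$ is the union of $E$ and an affine curve, meeting transversally at one point. Hence $H^1(B_0,T_{\cW/B})$ is a quotient of $H^1(E,T_{\cW/B}\otimes\cO_{\PP^1}(-1))=0$. The section extends modulo every power of $\lambda$, and Grothendieck's existence theorem applies.
\end{proof}

\begin{remark}\label{radial}
Let $\cX\to\AAA^1$ be a family of cones. Let $\gamma$ be an arc at $p$ whose center is $\rho(0,1)$, for a free map $\rho$ of degree $e$ to the smooth part of the fiber over $p$. Apply the lemma, with $t-p$ in place of $t$, to the smooth locus of the family twisted by the line bundle $\cO_B(-eE)$. The section over $B_0$ is given by $\rho$ and $\gamma$. We obtain a wedge with special arc $(t-p)^e\cdot\gamma$, all of whose generic arcs are regular.
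\end{remark}

The next lemma is a result of \cite{JLR}. We include a short proof.

\begin{lemma}\label{genus}
Let $V$ be a klt Fano variety, and $V^\circ\subseteq V_{\rm reg}$ an open subset whose complement has codimension at least two. There are a smooth projective curve $C$ and a morphism $f\colon C\to V^\circ$ with $H^1(C,f^*T_V(-p-q))=0$ for all $p,q\in C$.
\end{lemma}

\begin{proof}
Fix an ample divisor $H$, and let $\cF\subseteq T_V$ be the part of the Harder--Narasimhan filtration with positive slopes. It is a foliation with algebraic leaves \cite[Theorem~1.1]{CP}. Suppose that $\cF\neq T_V$. Let $M\neq0$ be the divisor on $V$ obtained from a general very ample divisor on the space of leaves. There is a klt boundary $\Delta\sim_\QQ-K_V$ with $\Delta\geq\alpha M$ for some $\alpha>0$. By \cite[Theorem~3.4]{CP}, applied on a resolution, the sum of $K_\cF$ and the horizontal part of $\Delta$ has nonnegative $H$-degree. Hence $c_1(T_V/\cF)=K_\cF-K_V$ has positive degree, a contradiction.

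By the Mehta--Ramanathan theorem, $T_V$ is therefore ample on a general complete intersection curve of high degree, and such a curve lies in $V^\circ$. Reduce modulo a large prime, and compose with a high power of the Frobenius morphism. Ample bundles on curves are $p$-ample \cite{Har}, so the resulting map satisfies the required vanishing. It is then a smooth point of the relative scheme of morphisms, and so it lifts to characteristic zero.
\end{proof}

For the remaining arguments we may assume that $k$ is uncountable. A homogeneous map $\AAA^2\to X$ has a germ at every point of $\PP^1$. This is an arc, well defined up to the action of $\Gm(k[[t]])$, which preserves smoothability.

\begin{lemma}\label{global}
Let $X$ be a klt cone. Suppose that a very general point of $X$ lies on a homogeneous map $\AAA^2\to X$ of positive degree all of whose germs are smoothable. Then the conclusion of Theorem~\ref{cone} holds for $X$.
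\end{lemma}

\begin{proof}
Choose $x$, of degree $w$, and $y$ as in Remark~\ref{primitive}. Let $t$ be a coordinate on $\PP^1$, with $\infty=(0:1)$. Let $Q$ be the scheme of homogeneous maps $(x,y)$ of degree $e$ that satisfy $g_0(x,y)=0$ and $\delta(\infty)\neq0$. Every such map lifts to $X$. Taking $P$ proportional to $\delta(x,y)$, we get a morphism from $Q$ to the subscheme of $\cD=\cD_{e'}$ defined by $\deg x\leq ew$, where $e'=e\deg\delta$.

This morphism is \'etale. Indeed, an infinitesimal deformation of the image point gives a deformation of $x$, and a deformation of the root $y$ on the formal discs at the zeros of $\delta$. On the complement of these zeros in $\PP^1$, the root deforms uniquely. By uniqueness, the deformations agree on the punctured discs, so they glue.

Let $\omega$ be a root of a homogeneous generator of a pluricanonical sheaf, and put $J=dx/\omega$. A power of $J$ is a regular function that divides a power of $\delta$. Let $\iota=e\deg J$ be the total order of $J$. By Lemma~\ref{dimension}~ii) and Remark~\ref{deformations}, the components of $\cD^{\rm sm}$ that meet the image of $Q$ have codimension at most $\iota$. The condition $\deg x\leq ew$ consists of $n(3e'-ew-1)$ equations. Hence every component $T$ of the inverse image of $\cD^{\rm sm}$ in $Q$ satisfies
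\begin{equation}\label{expected}
\dim T\geq n(ew+1)-\iota.
\end{equation}
As $e$ varies, there are countably many such components. By hypothesis, the evaluation at $\infty$ is dominant on one of them. We fix this $T$, and let $\rho$ be its generic member, over $\kappa=\overline{k(T)}$.

The vectors $\partial x$, for $\partial$ a $k$-derivation of $\kappa$, form a space of dimension $\dim T$. They generate a subsheaf $\cN\subseteq\cO_{\PP^1}(ew)^n$ of rank $n$. Let $\mu_p$ be its colength at $p$. Since $\cN$ is globally generated,
\begin{equation}\label{actual}
\dim T\leq h^0(\cN)=n(ew+1)-\sum_p\mu_p.
\end{equation}
We claim that $\mu_p\geq\ord_pJ$, with strict inequality if $\rho(p)$ is a singular point of $X$.

Let $\Gamma\colon\Spec\kappa'[[\lambda,t-p]]\to X$ be a smoothing of the germ at $p$. Choose derivations $\partial_1,\ldots,\partial_n$ computing $\mu_p$, and extend them so that they kill $\lambda$ and $t$. A power of $\omega(\partial_1\Gamma,\ldots,\partial_n\Gamma)$ is a regular function on the punctured spectrum, hence on the whole spectrum. Restricting to $\lambda=0$ gives $\mu_p\geq\ord_pJ$. If equality holds, this function is a unit. In that case the $\partial_i\Gamma$ form a basis of $\Gamma^*T_X$ on the punctured spectrum, so $\partial\Gamma/\partial\lambda=\sum_ib_i\partial_i\Gamma$ with $b_i$ regular. The derivation $\partial=\partial/\partial\lambda-\sum_ib_i\partial_i$ kills all functions coming from $X$. It therefore preserves the ideal generated by the equations of the singular locus of $X$. This ideal contains a power of $\lambda$, and $\partial\lambda=1$, so it is the unit ideal. This proves the claim. (A Jacobian computation on wedges is used for a related purpose in \cite{dFD}.)

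Comparing (\ref{expected}) and (\ref{actual}), we see that $\rho$ maps $\AAA^2\smallsetminus\{0\}$ to $X_{\rm reg}$. The family is dominant and the characteristic is zero, so its general member is free. The evaluation map is smooth on the space of free maps, hence a general free map avoids $Z$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{cone} and \ref{local}]
Theorem~\ref{local} is trivial in dimension one. We argue by induction.

\smallskip
\noindent{\bf Step 1}. \emph{Theorem~\ref{local} in dimension $n-1$ implies Theorem~\ref{cone} in dimension $n$.}

Put $F=\Proj\cO(X)$ and $V=\Proj\cO(X)[z]$, with $\deg z=1$. The action of $\Gm$ on $X\times\AAA^1$ is free in codimension one, so $V$ is a klt Fano variety. Let $V^\circ$ be the quotient of the locus in $(X_{\rm reg}\smallsetminus\{0\})\times\AAA^1$ where the action is free. Let $y\in F$ be a very general point. Near $y$, the punctured cone is a smooth $\Gm$-bundle over $F$. By Lemma~\ref{genus}, there is a one-parameter family of maps $C\to V^\circ$ such that the induced maps $C\to F$ send $p$ to $y$, and send $q$ to a varying point.

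By the rigidity lemma, as in Mori's bend-and-break, the rational map to $F$ from the compactified family is not defined at some point $(p,\lambda=0)$. One of the exceptional curves in a resolution of the indeterminacy maps onto a rational curve through $y$. After extracting a root of $\lambda$, this curve is obtained by a substitution $t_C=\alpha(\lambda)+\lambda^mt$, where $t_C$ is a coordinate on $C$ at $p$, followed by setting $\lambda=0$. We thus have a nonconstant map $R\colon\PP^1\to F$ through $y$, with coordinate $t$.

For every finite value $t_0$ of $t$, the family gives a morphism from the spectrum of $k[[\lambda,t-t_0]][\lambda^{-1}]$ to $V^\circ$. This ring is factorial, so the induced map to $F$ lifts to $X_{\rm reg}$. After acting by a power of $\lambda$, the lift is defined at the generic point of $\lambda=0$, and maps it to $X_{\rm reg}\smallsetminus\{0\}$. By normality it is then defined everywhere. Hence the germ of $R$ at every point other than $\infty$ has a smoothable lift to $X$.

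After a ramified base change, the germ at $\infty$ lifts to a slice $X'=\{u=1\}$, where $u$ is a homogeneous function of positive degree. The action map $\Gm\times X'\to X$ is \'etale. Thus $X'$ is klt of dimension $n-1$, and by induction the lifted germ becomes smoothable after a further base change. Compose $R$ with a cyclic cover $\PP^1\to\PP^1$ of suitable degree, branched at $\infty$ and at a general point. Now every germ has a smoothable lift. These lifts differ from a fixed rational lift of $R$ by elements of the local fields of $\PP^1$, and we may take almost all of these elements to be units. Their orders define a divisor on $\PP^1$. Twisting by this divisor, we get a homogeneous map $\AAA^2\to X$ with smoothable germs. Its degree is positive because $R$ is not constant. We conclude by Lemma~\ref{global}.

\smallskip
\noindent{\bf Step 2}. \emph{Theorem~\ref{cone} in dimensions at most $n$ implies Theorem~\ref{local} in dimension $n$.}

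We may assume that $X$ is affine. Let $Y\to X$ be a projective log resolution, which is an isomorphism over $X_{\rm reg}$, with reduced exceptional divisor $D$. Since $X$ is klt, a $(K_Y+D)$-MMP with scaling over $X$ contracts all components of $D$. We number them $D_1,\ldots,D_s$ in the order in which they are contracted. We prove by descending induction on $j$ that there is $b_j>0$ with the following property.
\begin{enumerate}
\item[$(*)_j$] Every arc centered at the generic point of $D_j$, whose order along $D_j$ is finite and divisible by $b_j$, is smoothable on $X$.
\end{enumerate}

We first note a consequence. Let $\gamma$ be an arc on $Y$ or on one of the models in the MMP, centered at a log smooth point. Suppose that for each $D_i$ through its center, $(*)_i$ holds and the order $m_i$ of $\gamma$ along $D_i$ is divisible by $b_i$. Then $\gamma$ is smoothable on $X$. To see this, choose coordinates $y$ such that these $D_i$ are given by $y_i=0$. Write $y_i(\gamma)=t^{m_i}u_i(t)$, with $m_i=0$ for the remaining coordinates. Consider the wedge
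$$y_i=(t-i\lambda)^{m_i}(u_i(t)+c_i\lambda),$$
where the $c_i$ are indeterminates. Differentiating with respect to the $c_i$ shows that every height one prime other than $(\lambda)$ maps to a point of codimension at most one. Hence each generic arc is either centered in $X_{\rm reg}$ or covered by some $(*)_i$. This proves the assertion. In particular, the theorem follows once all $(*)_j$ are known.

Assume now that $(*)_i$ holds for $i>j$. Let $Y'$ be the $\QQ$-factorial dlt model from which $D_j$ is contracted. Let $F$ be the geometric generic fiber of the Stein factorization of the contraction restricted to $D_j$. For a large common multiple $b$ of the $b_i$ with $i>j$, put
$$L=-D_j+\frac1b\sum_{i>j}D_i,\qquad\Delta=D_j+\Big(1-\frac1b\Big)\sum_{i>j}D_i.$$
Both $L$ and $-(K_{Y'}+\Delta)$ are positive on the contracted ray, and $(Y',\Delta)$ is plt. Let
$$W=\Spec_{Y'}\bigoplus_{m\in\ZZ}\cO_{Y'}(\lfloor mL\rfloor).$$
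At a codimension one point of $D_j$, either $(Y',\sum_{i\geq j}D_i)$ is log smooth, or it is transversally a cyclic quotient surface singularity whose local class group is generated by $D_j$, and no other $D_i$ passes through the point. Hence there is an open subset $Y^\circ\subseteq Y'$, containing all codimension one points of $D_j$, over which both $W$ and the inverse image $\widetilde D$ of $D_j$ are smooth. We may assume that $Y^\circ\smallsetminus D_j$ is log smooth.

The same local description shows that the orbifold divisor of the cone over $(F,L|_F)$ is the different of $\Delta$ on $F$. This cone is therefore klt \cite{Kol}, and outside codimension two it agrees with the part of $\widetilde D$ over $F$. By Theorem~\ref{cone}, a general point of this part lies on a free map $\rho$ of some degree $e$, whose image lies over $Y^\circ$. Let $b_j=-\deg\rho^*\widetilde D$, which is positive because $D_j$ is negative on the contracted ray. The bundle $\rho^*T_W(-\log\widetilde D)$ is nef, being a successive extension of trivial bundles and of the pull-back of the tangent bundle of the cone.

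Let $\gamma$ be as in $(*)_j$, of order $mb_j$. Lift it to $W$, and choose $\rho$ as above, of degree $me$, with $\rho(0,1)$ equal to its center. Twist $W|_{Y^\circ}$ by $\cO_B(-meE)$. Let $\cW\to B$ parametrize a point of this twist together with an isomorphism between the fibers of $\cO(\widetilde D)$ and $\cO_B(mb_jE)$ that matches their canonical sections. Then $\cW$ is smooth over $B$, and its relative tangent bundle is induced by $T_W(-\log\widetilde D)$. The maps $\gamma$ and $\rho$ define a section over $B_0$, which extends by Lemma~\ref{gluing}. The resulting morphism $B\to Y^\circ\to X$ descends to a wedge with special arc $\gamma$. Its generic arcs avoid $D_j$ and lift to $W$, so their orders along the $D_i$ with $i>j$ are divisible by $b$. They are smoothable by the consequence noted above, and therefore so is $\gamma$.
\end{proof}

\end{document}
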